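\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\tc}{t_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{A note on the speed-up of multiple random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the time needed to cover a finite graph by one random walk and by
$k$ independent random walks, from the worst starting vertex. We prove that the
ratio is at most of order $k$ and, when $k$ does not exceed the number of
vertices, at least of order $\log k$. These are the two conjectures of Alon,
Avin, Kouck\'y, Kozma, Lotker and Tuttle. The proofs regard the graph as a
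measured metric space and reduce the problem to balls and finite nets. The
constants are universal, and the bounds extend to weighted graphs and to
compact resistance spaces.
\end{abstract}

\maketitle

\section{Introduction}

This note is concerned with the time that can be saved by exploring a graph
with several independent random walks instead of one. Multiple walks appear in
the connectivity algorithm of Broder, Karlin, Raghavan and Upfal \cite{BKRU},
where they start from the stationary law. Alon, Avin, Kouck\'y, Kozma, Lotker
and Tuttle \cite{AAKKLT} considered the mean time $C_k$ needed to cover a graph
with $n$ vertices by $k$ walks issued from the worst vertex, and called
$S_k=C_1/C_k$ the speed-up. They showed that $S_k$ is of order $k$ on complete
graphs and of order $\log k$ on cycles. They conjectured that these two
behaviours are extremal, that is, for every connected graph:
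\[
S_k=O(k)\quad\text{for all }k,
\qquad\text{and}\qquad
S_k=\Omega(\log k)\quad\text{for }k\le n.
\]

Efremenko and Reingold \cite{ER} and Els\"asser and Sauerwald \cite{ES} obtained
general upper bounds of orders $k\log n$ and $k^2$, and the linear bound under
additional assumptions. Rivera, Sauerwald and Sylvester \cite{RSS} related $C_k$
to partial mixing times and computed its order for several families of graphs.
Hermon and Sousi \cite{HS} proved that stationary walks always have an at least
linear speed-up. They also proved that the speed-up from the worst starting
points is of order $k$ as long as $k$ is at most the ratio of the cover time to
the mixing time. The remaining case is that of walks which have no time to mix,
and as far as we know both conjectures were still open. For a single walk, the
order of the cover time was determined by Ding, Lee and Peres \cite{DLP} in
terms of the Gaussian free field; see also Zhai \cite{Zhai}, and
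\cite{KKLV,BDNP} for earlier uses of the resistance metric.

We prove both conjectures, for all weighted graphs, in Corollary
\ref{cor:main}. Theorem \ref{theo:main} gives more. The lower bound holds for
arbitrary starting points, and it improves to $H\log(1+k/H)$, where $H$ is the
ratio of the cover time to the maximal hitting time.

Our proofs resemble the treatment of measured metric spaces by Abraham, Delmas and
Hoscheit \cite{ADH}, which builds on Gromov's compactness theorem. There, a
family of spaces is controlled by restricting to balls and by choosing, annulus
by annulus, nets whose cardinality is bounded uniformly over the family.
Once the commute time metric is divided by the cover time, all weighted graphs
satisfy the pre-compactness criterion of \cite{ADH}, with $\epsilon$-nets of
size $e^{O(1/\epsilon)}$. We show that $e^{O(1/\epsilon)}$ walks quickly reach
every point of the net and then cover the ball around it, which gives the
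logarithmic bound. For the linear bound the radius has to vary from point to
point: it is the Green function on the diagonal of a killed walk, and its level
sets play the part of the annuli. Finally, moving the mass of a space onto a
net, as in \cite{ADH}, carries both bounds over to compact spaces.

Section \ref{sec:main} contains the definitions and the statements. Compact
spaces are treated in Section \ref{sec:appli}. The logarithmic bound is proved
in Section \ref{sec:log} and the linear bound in Section \ref{sec:lin}.

\section{Main results}
\label{sec:main}

The letter $K$ denotes a finite universal constant, which may change from line
to line. The universal constants $K_0$ and $K_1$ are fixed.

\subsection{Weighted graphs as measured metric spaces}

Let $V$ be a set with $n\ge2$ elements and let $P$ be an irreducible transition
matrix on $V$, reversible with respect to a probability measure $\pi$. The
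corresponding chain is the random walk on the weighted graph with conductances
$\pi(x)P(x,y)$, loops being allowed. Let $T_y$ be the number of steps made
until the first visit to $y$. We set:
\[
R(x,y)=\E_x[T_y]+\E_y[T_x],\qquad \thit=\max_{x,y}\E_x[T_y],\qquad
\Delta=\max_{x,y}R(x,y)\le2\thit .
\]
The commute time $R$ is the effective resistance for these conductances, and it
is a metric. We refer to \cite{AF} for this and the other classical facts in
this subsection. We write $B(z,r)$ for the closed ball of $(V,R)$ with center
$z$ and radius $r$.

We also run the walk in continuous time, letting it wait an independent
standard exponential time before each step. A piece of trajectory then has both
a number of steps and a duration, and at an integrable stopping time these have
the same mean. The local time $L^z_s$ is the time spent at $z$ before time $s$,
divided by $\pi(z)$. Let $\sigma^z(\ell)=\inf\{s;\ L^z_s>\ell\}$. Then
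$\E_z[\sigma^z(\ell)]=\ell$. Under $\P_z$, the local time at $z$ before the first
visit to $y$ is exponential with mean $R(z,y)$.

For $z\in A\subset V$, let $\lambda(z,A)$ be the mean local time accumulated at
$z$ by the walk started at $z$, until it has visited all of $A$. The occupation
identity for stopping times gives:
\begin{equation}
\label{eq:cycle}
\lambda(z,A)=\E_z[\text{time needed to visit all of $A$ and be back at $z$}].
\end{equation}

\subsection{The speed-up}

Consider $k$ independent walks, and let $\tau_k$ be the first step at which
every vertex has been visited by at least one of them. We set:
\[
C_k=\max_{v\in V}\E_{(v,\dots,v)}[\tau_k],\qquad
\bar C_k=\max_{x_1,\dots,x_k\in V}\E_{(x_1,\dots,x_k)}[\tau_k]\ge C_k,
\]
as well as $\tc=C_1$, $S_k=\tc/C_k$ and $H=\tc/\thit\ge1$.

\begin{theo}
\label{theo:main}
For every weighted graph and every $k\ge1$:
\begin{itemize}
\item[(i)] We have
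\[
\bar C_k\le K\left(\frac{\thit}{\log(1+k/H)}+\log k\right).
\]
For continuous-time walks, this holds without the term $\log k$.
\item[(ii)] We have $\tc\le K\,k\,C_k$.
\end{itemize}
\end{theo}

The conjectures of \cite{AAKKLT} follow.

\begin{cor}
\label{cor:main}
For every weighted graph with $n$ vertices, we have $S_k\le Kk$ for all
$k\ge1$. For $1\le k\le e^{\sqrt n}$, and in particular for $k\le n$, we have:
\[
S_k\ge\frac{\tc}{\bar C_k}\ge\frac1K\,H\log\left(1+\frac kH\right)
\ge\frac1K\log(1+k).
\]
\end{cor}

Since $C_k\ge1$, some restriction on $k$ is necessary in the lower bound.
Complete graphs and cycles show that the orders $k$ and $\log k$ cannot be
improved.

\subsection{Nets and killed walks}

It is proved in \cite[Section 2]{ADH} that a family of rooted compact measured
metric spaces is relatively compact for the Gromov-Hausdorff-Prokhorov metric
when the diameters, the total masses and, for each $\epsilon>0$, the minimal
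cardinalities of $\epsilon$-nets are bounded. The next statement is the starting
point for (i) of Theorem \ref{theo:main}. The bound on nets is known, see
\cite{KKLV,DLP}.

\begin{prop}
\label{prop:net}
For every $r>0$, the set $V$ is covered by at most $\exp(K_0\tc/r)$ balls of
radius $r$. Consequently the family of all spaces $(V,R/\tc,\pi)$, with
arbitrary roots, is relatively compact for the Gromov-Hausdorff-Prokhorov
metric.
\end{prop}

For $t>0$, a \emph{$t$-killed walk} is a continuous-time walk stopped at an
independent exponential time with mean $t$. Let $N_v$ be the number of
independent $t$-killed walks, started one after the other from $v$, that are
needed to cover $V$. Part (ii) of Theorem \ref{theo:main} will be deduced from
the following criterion.

\begin{prop}
\label{prop:killed}
Let $t>0$ and let $N$ be an integer such that $\E[N_v]\le N$ for all $v\in V$.
Then $\tc\le KNt$.
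\end{prop}

Up to a linear change of time, every irreducible reversible continuous-time
chain on a finite set is the continuous-time walk of some matrix $P$. Hence
Proposition \ref{prop:killed} and the continuous-time version of (i) apply to
all such chains.

\section{Application to compact resistance spaces}
\label{sec:appli}

Let $(M,R)$ be a compact resistance metric space with at least two points and
diameter $\Delta$, and let $\mu$ be a probability measure with full support.
Examples are the Sierpi\'nski gasket and compact real trees. We use the
following facts, see \cite{Kigami} and \cite[Section 2]{CHK}. There is an
associated recurrent Hunt process $X$, with local times such that:
\begin{equation}
\label{eq:green}
\int_M L^y_s\,\mu(dy)=s,\qquad
\E_x[L^y_{T_z}]=\tfrac12\big(R(x,z)+R(y,z)-R(x,y)\big).
\end{equation}
If $\nu$ is a probability measure with finite support $F$, then $X$
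time-changed by $\int L^y_s\,\nu(dy)$ is the reversible chain on $F$ with
stationary law $\nu$ and commute times $R$.

For $k$ independent copies of $X$, let $\tau_k$ be the infimum of the times at
which the union of their ranges is dense. For a diffusion this is the usual
cover time. We define $C_k$, $\bar C_k$, $\tc$, $\thit$ and $H$ as before, with
suprema in place of maxima.

\begin{cor}
For all $k\ge1$ we have $\tc\le KkC_k$ and, if $\tc$ is finite,
$\bar C_k\le K\thit/\log(1+k/H)$.
\end{cor}

\begin{proof}
Let $(F_j,j\ge1)$ be increasing finite $(1/j)$-nets of $M$, with at least two
points. Let $\mu_j$ be the image of $\mu$ under a measurable nearest point
projection onto $F_j$. It charges every point of $F_j$, and $(F_j,R,\mu_j)$ is
the approximation of $(M,R,\mu)$ used in \cite{ADH}. Let $X^j$ be the time
change of $X$ by $A^j_s=\int L^y_s\,\mu_j(dy)$, and let $\tc^j$ be its cover
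time.

We first compare the clocks. Let $\rho=R(y,z)>0$ and cut the path, after time
$T_y$, into successive round trips from $y$ to $z$ and back. Each has mean
duration $\rho$, and the $i$-th one gives to $y$ and $z$ exponential local times
$\xi_i$ and $\xi_i'$ with mean $\rho$. By Wald's identity, the number $J$ of
trips begun by time $s$ satisfies $\rho\,\E_x[J]\le s+2\Delta$. The difference
$L^y_s-L^z_s$ equals $\sum_{i\le J}(\xi_i-\xi'_i)$ up to an error at most
$L^z_{T_y}+\max_{i\le J}(\xi_i+\xi'_i)$. Wald's identities thus bound its second
moment by $K\rho^2(1+\E_x[J])\le K\rho(s+\Delta)$. Integrating against $\mu$, we
get for every $s>0$:
\begin{equation}
\label{eq:clock}
\lim_{j\to\infty}\ \sup_{x\in M}\E_x\big[(A^j_s-s)^2\big]=0.
\end{equation}

By quasi-left continuity, a given point is a.s.\ visited as soon as it lies in
the closure of the range. So the time needed by $k$ copies of $X$ to visit $F_j$
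increases a.s.\ to $\tau_k$. Moreover \eqref{eq:cycle} holds for $X$ when $A$ is
finite. Indeed, order $A$, aim each time at the first unvisited point, and
finally at $z$. By \eqref{eq:green}, the mean local time at $y$ along this
closed tour does not depend on $y$. Since $\lambda(z,F_j)$ is the same for $X$
and $X^j$, we deduce:
\begin{equation}
\label{eq:tcj}
\tc^j\le2\tc\qquad\text{and}\qquad
\tc\le\Delta+2\liminf_j\tc^j\le4\liminf_j\tc^j .
\end{equation}

Let $s>4C_k$. By \eqref{eq:clock}, for $j$ large and every $v\in F_j$, $k$ copies
of $X^j$ started at $v$ cover $F_j$ by time $2s$ with probability at least
$1/2$. A $2s$-killed walk survives until time $2s$ with probability $1/e$, so
Proposition \ref{prop:killed} applies with $t=2s$ and $N=6k$. Together with
\eqref{eq:tcj}, this gives the first bound.

For the second one, fix the $k$ starting points and put them in $F_1$. The
function $(a,b)\mapsto a/\log(1+ka/b)$ is homogeneous of degree one and increases
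in each variable. By \eqref{eq:tcj} and (i) of Theorem \ref{theo:main}, the cover
time $\tau^j_k$ of $F_j$ by $k$ copies of $X^j$ has mean at most
$K\thit/\log(1+k/H)$. By \eqref{eq:clock}, we have
$\P(\tau_k>2s)\le\liminf_j\P(\tau^j_k>s)$. Fatou's lemma concludes.
\end{proof}

\section{The logarithmic lower bound on the speed-up}
\label{sec:log}

\subsection{Gaussian estimates and proof of Proposition \ref{prop:net}}

The Gaussian free field pinned at $z$ is the centered Gaussian vector
$(\eta_x,x\in V)$ with $\eta_z=0$ and $\E[(\eta_x-\eta_y)^2]=R(x,y)$. For a
non-empty $A\subset V$, the quantity
\[
\gamma(A)=\E\Big[\max_{x\in A}\eta_x\Big]
\]
does not depend on $z$. We shall use four known results. In the first two, the
walk starts at $z$ and is independent of $\eta$.
\begin{itemize}
\item The generalized second Ray-Knight theorem \cite{EKMRS}: the vectors
$(L^x_{\sigma^z(\ell)}+\frac12\eta_x^2)_{x\in V}$ and
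$(\frac12(\eta_x+\sqrt{2\ell})^2)_{x\in V}$ have the same law.
\item The domination of Lupu \cite{Lupu} and Zhai \cite[Theorem 3.1]{Zhai}: the
vector $((2L^x_{\sigma^z(\ell)})^{1/2})_{x\in V}$ is stochastically dominated by
$(\max(\eta_x+\sqrt{2\ell},0))_{x\in V}$.
\item Gaussian concentration \cite{BLM}: if $Z$ is the maximum of a centered
Gaussian vector with variances at most $r$, then $\P(Z\ge\E Z+s)$ and
$\P(Z\le\E Z-s)$ are at most $e^{-s^2/2r}$.
\item Sudakov's inequality \cite{BLM}: if the points of $F$ are at mutual
distances at least $r$, then $r\log|F|\le K\gamma(F)^2$.
\end{itemize}

The next lemma is a version for subsets of the main estimates of
\cite{DLP,Zhai}.

\begin{lem}
\label{lem:gauss}
Let $z\in A\subset V$.
\begin{itemize}
\item[(i)] We have $\gamma(A)^2\le16\,\lambda(z,A)$.
\item[(ii)] If $A\subset B(z,r)$ and $\ell\ge8\gamma(A)^2$, then the walk started
at $z$ fails to cover $A$ by time $\sigma^z(\ell)$ with probability at most
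$4e^{-\ell/16r}$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\gamma=\gamma(A)$ and $D=\max_{y\in A}R(z,y)$. Since $\lambda(z,A)\ge D$,
we may assume in (i) that $\gamma^2>16D$. Take $\ell=\gamma^2/8$. By the
domination, $A$ is covered at time $\sigma^z(\ell)$ with probability at most:
\[
\P\Big(\max_A(-\eta)<\gamma/2\Big)\le e^{-\gamma^2/8D}\le1/2.
\]
Thus $\lambda(z,A)\ge\ell/2$, which is (i).

For (ii), set $b=\sqrt{\ell/2}\ge2\gamma$. By concentration,
$q=\P(\max_A|\eta|\ge b)$ is at most $2e^{-\ell/16r}$. If $A$ is not covered and
$\max_A|\eta|<b$, then $L^x_{\sigma^z(\ell)}+\eta_x^2/2<b^2/2$ for some $x\in A$.
By the Ray-Knight theorem, the latter event has probability
$\P(\min_A|\eta+2b|<b)\le q$. So the probability in (ii) is at most $2q$.
\end{proof}

Take $A=V$ and use \eqref{eq:cycle}. Part (i), and part (ii) integrated in
$\ell$, give:
\begin{equation}
\label{eq:DLP}
\gamma(V)^2\le32\,\tc\qquad\text{and}\qquad \tc\le8\gamma(V)^2+64\Delta .
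\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:net}]
Let $F$ be a maximal set of points at mutual distances at least $r$. The balls
of radius $r$ centered in $F$ cover $V$. Sudakov's inequality and \eqref{eq:DLP}
give $\log|F|\le K_0\tc/r$. The spaces $(V,R/\tc,\pi)$ have mass $1$ and diameter
at most $2$, so the criterion of \cite{ADH} applies.
\end{proof}

\subsection{Proof of (i) of Theorem \ref{theo:main}}

We send many walks to each point of a net, and we let them cover the
surrounding ball.

\subsubsection{Reaching the net}

A walk can travel $m$ times faster than usual at a cost exponential in $m$. The
proof uses Moser's bound on the energy of the logarithm of a positive solution
\cite{Moser}.

\begin{lem}
\label{lem:fast}
Let $m\ge1$, $r\ge\Delta/m$ and $x,y\in V$. With probability at least
$e^{-2m}/2$, the continuous-time walk started at $x$ reaches $y$ by time $r$ and
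in at most $2r+4m$ steps.
\end{lem}

\begin{proof}
Let $\tilde T$ be the continuous hitting time of $y$. Set $\alpha=4m/r$ and
$f(w)=\E_w[e^{-\alpha\tilde T}]\in(0,1]$. We have $Pf-f=\alpha f$ outside $y$, and
$Pf(y)\le f(y)=1$. The inequality $(\log a-\log b)^2\le a/b+b/a-2$ and
reversibility give:
\[
\frac12\sum_{w,w'}\pi(w)P(w,w')\big(\log f(w)-\log f(w')\big)^2
\le\sum_w\pi(w)\left(\frac{Pf(w)}{f(w)}-1\right)\le\alpha .
\]
By the variational formula for the resistance, we get
$(\log f(x))^2\le\alpha R(x,y)\le4m^2$. Hence:
\[
\P_x(\tilde T\le r)\ge f(x)-e^{-\alpha r}\ge e^{-2m}-e^{-4m}.
\]
The number of steps made by time $r$ is Poisson with mean $r$. It exceeds
$2r+4m$ with probability at most $e^{(e-1)r-2r-4m}\le e^{-4m}$. Finally,
$e^{-2m}-2e^{-4m}\ge e^{-2m}/2$.
\end{proof}

\subsubsection{Covering a ball}

Fix $r>0$. A \emph{loop} at $z$ is a walk started at $z$ and stopped at time
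$\sigma^z(64r)$. We call it \emph{short} if it has at most $128r$ steps. By
Markov's inequality, this has probability at least $1/2$.

\begin{lem}
\label{lem:ball}
Let $j\ge4\tc/r$ be an integer. Then $j$ independent loops at $z$, each
conditioned to be short, fail to cover $B(z,r)$ with probability at most
$e^{-j}$.
\end{lem}

\begin{proof}
Without the conditioning, the concatenation of the loops is a walk stopped at
$\sigma^z(64rj)$, and $64rj\ge8\gamma(V)^2$ by \eqref{eq:DLP}. By Lemma
\ref{lem:gauss}, it fails with probability at most $4e^{-4j}$. The conditioning
multiplies this bound by at most $2^j$, and $4\cdot2^je^{-4j}\le e^{-j}$.
\end{proof}

\subsubsection{Choice of the radius}

Set $K_1=32(K_0+3)$. We claim that if
\begin{equation}
\label{eq:cond}
m\ge1,\qquad \Delta/m\le r\le2\tc\qquad\text{and}\qquad ke^{-2m}\ge K_1\tc/r,
\end{equation}
then
\begin{equation}
\label{eq:claim}
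\bar C_k\le2(130r+4m).
\end{equation}

Start the $k$ walks anywhere and fix $z\in V$. Say that a walk is \emph{useful}
if it reaches $z$ within $2r+4m$ steps and the loop that begins at its first
visit to $z$ is short. By Lemma \ref{lem:fast}, the walks are useful
independently, each with probability at least $p=e^{-2m}/4$. By the Chernoff
bound, at least $j=\lceil kp/2\rceil$ of them are useful, except with probability
at most $e^{-kp/8}$. Given the set of useful walks, their loops are independent
and conditioned to be short, by the strong Markov property. Since
\eqref{eq:cond} gives $j\ge4\tc/r$, Lemma \ref{lem:ball} shows that $B(z,r)$ is
covered within $130r+4m$ steps, except with probability at most $2e^{-kp/8}$.

We sum over the balls given by Proposition \ref{prop:net}. The probability that
$V$ is not covered within $130r+4m$ steps is at most:
\[
2\exp\big(K_0\tc/r-kp/8\big)\le2e^{-3\tc/r}\le2e^{-3/2}<1/2.
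\]
The starting points being arbitrary, the Markov property gives
\eqref{eq:claim}.

Now set $x=k/H$ and $x_0=e^6K_1^2$. Assume first that $x\ge x_0$, and take
$m=\frac16\log x$ and $r=2\thit/m$. The first two conditions in \eqref{eq:cond}
are clear. The third one reads $x^{2/3}\ge K_1m/2$, which holds because
$x^{1/2}\ge K_1$ and $x^{1/6}\ge m$. As $\frac1{12}\log(1+x)\le m\le\log k$,
inequality \eqref{eq:claim} gives (i).

Assume next that $x<x_0$, and take $m=1$ and $r=2x_0\tc/k=2x_0\thit/x$. Then
$r\ge2\thit\ge2$. If $k\ge x_0$, then \eqref{eq:cond} holds and
$\bar C_k\le264r$. If $k<x_0$, then $\bar C_k\le\tc\le r$. In both cases (i)
follows from $\log(1+x)\le x$.

For continuous-time walks, call a loop short if its duration is at most $128r$,
and ask useful walks to reach $z$ by time $r$. The same argument gives
\eqref{eq:claim} without the term $4m$, and thus (i) without the term $\log k$.

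\section{The linear upper bound on the speed-up}
\label{sec:lin}

\subsection{First results}

Fix $t>0$. Let $u(x,y)$ be the probability that a $t$-killed walk started at $x$
visits $y$, and let $g(y)$ be the mean local time at $y$ of a $t$-killed walk
started at $y$. The Green function $u(x,y)g(y)$ is symmetric and the mean
lifetime is $t$, so that:
\begin{equation}
\label{eq:sym}
u(x,y)g(y)=u(y,x)g(x)\qquad\text{and}\qquad
\sum_{x\in V}\pi(x)u(x,y)=\frac t{g(y)}\cdot
\end{equation}
The next lemma says that $g(z)$ is the distance from $z$ at which the killing
starts to matter.

\begin{lem}
\label{lem:radius}
For $y\ne z$, we have:
\[
1-u(y,z)\le\frac{R(y,z)}{g(z)},\qquad
u(z,y)\le\frac{g(z)}{R(y,z)},\qquad
u(z,y)u(y,z)\le\frac{g(z)}{g(z)+R(y,z)}\cdot
\]
\end{lem}

\begin{proof}
Write $R=R(y,z)$ and $g=g(z)$. Start the walk at $z$, and let $g'\le\min(g,R)$ be
its mean local time at $z$ until it is killed or visits $y$. The Markov property
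gives:
\begin{equation}
\label{eq:gprime}
1-u(z,y)u(y,z)=g'/g,
\end{equation}
and the first inequality follows.

Realize the killing time as the first mark of a Poisson process with rate $1/t$.
In the scale of the local time at $z$, the marked excursions from $z$ and the
marks received at $z$ form a Poisson point process. Its points which contain a
visit to $y$ have rate $1/R$, those which contain a mark have rate $1/g$, and
those of either kind have rate $1/g'$. Thus $1/g'\le1/R+1/g$, which gives the
third inequality by \eqref{eq:gprime}. The killed walk can visit $y$ only if the
first point of either kind contains a visit to $y$. This has probability
$g'/R\le g/R$.
\end{proof}

From now on we assume that $\E[N_v]\le N$ for all $v\in V$, and we set:
\[
\Lambda=Nt .
\]
Since $\E[N_v]\ge1/u(v,y)$, we have $u(v,y)\ge1/N$ for all $v$ and $y$. Cut a
single continuous-time walk at the points of an independent Poisson process with
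rate $1/t$, and call the pieces \emph{segments}. Given the past, each segment is
a $t$-killed walk, so it visits $y$ with probability at least $1/N$. Wald's
identity and \eqref{eq:sym} give, respectively:
\begin{equation}
\label{eq:apriori}
\thit\le\Lambda\qquad\text{and}\qquad\max_Vg\le\Lambda .
\end{equation}

We now adapt the random ordering argument of Matthews \cite{Matthews} to killed
walks.

\begin{lem}
\label{lem:matthews}
Let $\epsilon\in(0,1]$ and let $A\subset V$ be non-empty, with
$u(z,z')\le1-\epsilon$ for all distinct $z,z'\in A$. Then for every $v\in V$:
\[
\sum_{z\in A}u(v,z)\ge\frac{\epsilon}{6N}\,|A|\log(16|A|).
\]
\end{lem}

\begin{proof}
Let $a=|A|$ and $h_j=1+\frac12+\dots+\frac1j$. Let $p_1\le\dots\le p_a$ be the
values of $u(v,\cdot)$ on $A$. Fix $j\le a$, and list the $j$ points with the
smallest values in an independent uniform order $z_1,\dots,z_j$. Run killed walks
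from $v$ one after the other, and let $W_i$ be the number of walks needed to
visit $z_1,\dots,z_i$. We have $\E[W_1]\ge1/p_j$.

For $i\ge2$, consider the moment at which $z_1,\dots,z_{i-1}$ have just all been
visited. With probability $1/i$, the point $z_i$ is still unvisited. The current
walk is then at another point of $A$, so with conditional probability at least
$\epsilon$ it is killed before visiting $z_i$. In that case at least $1/p_j$
further walks are needed on average. Hence $\E[W_i-W_{i-1}]\ge\epsilon/(ip_j)$.
Summing over $i$, we get $N\ge\E[W_j]\ge\epsilon h_j/p_j$.

Since $h_j\ge jh_a/a$, this yields $\sum_jp_j\ge\epsilon ah_a/(2N)$. Finally
$h_a\ge\frac13\log(16a)$, by induction on $a$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:killed}}

By \eqref{eq:DLP} and \eqref{eq:apriori}, it suffices to show that
$\gamma(V)\le K\sqrt\Lambda$. We bound separately the contributions of a coarse
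net, of finer nets in the level sets of $g$, and of the balls centered on the
finer nets.

\subsubsection{The coarse net}

Scan $V$ in non-decreasing order of $g$, and keep $y$ if $R(y,z)\ge2g(y)$ for all
the points $z$ kept before. Let $F^*$ be the set of points kept. For every
$y\in V$ there is $y^*\in F^*$ such that:
\begin{equation}
\label{eq:star}
R(y,y^*)\le2g(y).
\end{equation}
Distinct points $z,z'$ of $F^*$ satisfy $R(z,z')\ge2\max(g(z),g(z'))$, and thus
$u(z,z')\le1/2$ by Lemma \ref{lem:radius}.

\begin{lem}
\label{lem:coarse}
We have $\gamma(F^*)\le K\sqrt\Lambda$.
\end{lem}

\begin{proof}
Fix $o\in F^*$ and cut the walk started at $o$ into segments. Let $A\subset F^*$
be non-empty. Let $U_i$ be the set of points of $A$ missed by the first $i$
segments, with $U_0=A$, and let $a_i=\E|U_i|$. Set $\delta=1/(12N)$ and
$\varphi(a)=a\log(16a)$, with $\varphi(0)=0$.

We apply Lemma \ref{lem:matthews} to $U_i$, taking for $v$ the starting point of
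the next segment. Given the past, that segment visits on average at least
$\delta\varphi(|U_i|)$ points of $U_i$. As $\varphi$ is convex on $[0,\infty)$,
Jensen's inequality gives $a_{i+1}\le a_i-\delta\varphi(a_i)$. Using
$1-s\le e^{-s}$, we obtain:
\[
16a_{i+1}\le(16a_i)^{1-\delta}.
\]
Since $(1-\delta)^{12N}\le1/2$, it follows that $a_{12N}\le\sqrt{|A|}/4$.

Let $q(z)$ be the probability that $z$ is missed by the first $12N$ segments. We
have shown that $\sum_{z\in A}q(z)\le\sqrt{|A|}/4$ for every $A\subset F^*$. So the
$j$-th largest value of $q$ on $F^*$ is at most $1/(4\sqrt j)$, and:
\[
\sum_{z\in F^*}q(z)^3\le\frac1{64}\sum_{j\ge1}j^{-3/2}<\frac12\cdot
\]

Let a round consist of $12N$ segments followed by a return to $o$. Successive
rounds are independent and identically distributed, with mean duration at most
$13\Lambda$ by \eqref{eq:apriori}. Three rounds cover $F^*$ with probability at
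least $1/2$. Wald's identity and \eqref{eq:cycle} give
$\lambda(o,F^*)\le78\Lambda$, and we conclude with Lemma \ref{lem:gauss}.
\end{proof}

\subsubsection{Nets of the level sets}

For $i\ge0$, we set:
\[
r_i=(9/10)^i\Lambda\qquad\text{and}\qquad V_i=\{y\in V;\ r_{i+1}<g(y)\le r_i\}.
\]
By \eqref{eq:apriori}, the sets $V_i$ partition $V$. Let $F_i$ be a maximal
subset of $V_i$ whose points are at mutual distances at least $r_i/4$. The balls
$B_z=B(z,r_i/4)$, for $z\in F_i$, cover $V_i$.

\begin{lem}
\label{lem:layers}
We have $|F_i|\le\exp(134\Lambda/r_i)$.
\end{lem}

\begin{proof}
We may assume that $F_i$ is non-empty. Let $z,z'\in F_i$ be distinct. Lemma
\ref{lem:radius} gives $u(z,z')u(z',z)\le4/5$, and \eqref{eq:sym} gives
$u(z,z')\le\frac{10}9u(z',z)$. Thus $u(z,z')\le\sqrt{8/9}\le19/20$. We apply Lemma
\ref{lem:matthews} with $\epsilon=1/20$ and integrate in $v$ against $\pi$. By
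\eqref{eq:sym}, we get:
\[
\frac{|F_i|\log(16|F_i|)}{120N}\le\sum_{z\in F_i}\frac t{g(z)}
\le\frac{10}9\,\frac{t\,|F_i|}{r_i}\cdot\qedhere
\]
\end{proof}

\subsubsection{Restriction to balls}

\begin{lem}
\label{lem:local}
For every $i\ge0$ and $z\in F_i$, we have $\gamma(B_z)\le7\sqrt\Lambda$.
\end{lem}

\begin{proof}
The radius of $B_z$ is at most $g(z)/2$, so $u(y,z)\ge1/2$ for $y\in B_z$ by Lemma
\ref{lem:radius}. By \eqref{eq:sym}, we can choose $v$ with $u(v,z)\le t/g(z)$. A
killed walk from $v$ then enters $B_z$ with probability at most $2t/g(z)$.

Take a sequence of independent killed walks from $v$. From each one that enters
$B_z$, say first at $y$, we build a closed path in three parts: an independent
walk from $z$ run until it visits $y$; the killed walk from its entrance in $B_z$
until it is killed; and an independent walk from there, run until it visits $z$.
The mean local time at $z$ of this path is at most $R(z,y)+g(z)\le3g(z)/2$. Each
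killed walk of the sequence therefore contributes a mean local time at most
$3t$.

Condition on which walks enter $B_z$ and on their entrance points. The middle
parts are then independent killed walks. By the strong Markov property, the
concatenation of all the closed paths is a continuous-time walk started at $z$.
It has covered $B_z$ once the first $N_v$ killed walks have been used. Wald's
identity gives $\lambda(z,B_z)\le3t\,\E[N_v]\le3\Lambda$. By Lemma
\ref{lem:gauss}, $\gamma(B_z)^2\le48\Lambda$.
\end{proof}

\subsubsection{Conclusion}

For $z\in F_i$, set $Z_z=\max_{y\in B_z}(\eta_y-\eta_{z^*})$, and let $Z$ be the
maximum of $Z_z$ over all $z\in\bigcup_iF_i$. Since the balls $B_z$ cover $V$, we
have:
\begin{equation}
\label{eq:split}
\gamma(V)\le\gamma(F^*)+\E[Z].
\end{equation}
The mean of $Z_z$ is $\gamma(B_z)$. By \eqref{eq:star}, the variables defining
$Z_z$ have variance at most $r_i/4+2r_i\le3r_i$. Gaussian concentration and
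Lemmas \ref{lem:layers} and \ref{lem:local} give, for $s\ge41$:
\[
\P\big(Z>(7+s)\sqrt\Lambda\big)
\le\sum_{i\ge0}\exp\left(\Big(134-\frac{s^2}6\Big)\Big(\frac{10}9\Big)^i\right)
\le Ke^{-s^2/12}.
\]
Hence $\E[Z]\le K\sqrt\Lambda$. With \eqref{eq:split} and Lemma \ref{lem:coarse},
we get $\gamma(V)\le K\sqrt\Lambda$. Proposition \ref{prop:killed} is proved.

\subsection{Proof of (ii) of Theorem \ref{theo:main} and of Corollary
\ref{cor:main}}

Let $t=\lceil2C_k\rceil\le3C_k$. From any vertex $v$, a group of $k$ walks of $t$
steps covers $V$ with probability at least $1/2$. A $t$-killed walk makes at
least $t$ steps with probability $(t/(t+1))^t\ge1/e$, independently of the
underlying discrete walk. Collecting such walks in groups of $k$, we get
$\E[N_v]\le2ek\le6k$. Proposition \ref{prop:killed} gives $\tc\le KkC_k$. This is
(ii), and it is the first assertion of Corollary \ref{cor:main}.

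For the second assertion, let $\beta_2,\dots,\beta_n\in[-1,1)$ be the eigenvalues
of $P$ other than $1$. The eigentime identity \cite{AF} gives:
\[
\thit\ge\sum_y\pi(y)\E_x[T_y]=\sum_{i=2}^n\frac1{1-\beta_i}\ge\frac{n-1}2\cdot
\]
If $k\le e^{\sqrt n}$, then $\log k\cdot\log(1+k/H)\le2n\le8\thit$. The term
$\log k$ in (i) of Theorem \ref{theo:main} can thus be absorbed in the first
one, and we obtain $\tc/\bar C_k\ge H\log(1+k/H)/K$. This last expression
increases with $H$, and $H\ge1$.

\begin{thebibliography}{99}

\bibitem{ADH} R. Abraham, J.-F. Delmas and P. Hoscheit. A note on the
Gromov-Hausdorff-Prokhorov distance between (locally) compact metric measure
spaces. \emph{Electron. J. Probab.} 18, 2013.

\bibitem{AF} D. Aldous and J. Fill. \emph{Reversible Markov chains and random
walks on graphs}. Unfinished monograph, 2002.

\bibitem{AAKKLT} N. Alon, C. Avin, M. Kouck\'y, G. Kozma, Z. Lotker and M. Tuttle.
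Many random walks are faster than one. \emph{Combin. Probab. Comput.} 20, 2011.

\bibitem{BDNP} M. Barlow, J. Ding, A. Nachmias and Y. Peres. The evolution of the
cover time. \emph{Combin. Probab. Comput.} 20, 2011.

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart. \emph{Concentration
inequalities}. Oxford University Press, 2013.

\bibitem{BKRU} A. Broder, A. Karlin, P. Raghavan and E. Upfal. Trading space for
time in undirected $s$-$t$ connectivity. \emph{SIAM J. Comput.} 23, 1994.

\bibitem{CHK} D. Croydon, B. Hambly and T. Kumagai. Time-changes of stochastic
processes associated with resistance forms. \emph{Electron. J. Probab.} 22, 2017.

\bibitem{DLP} J. Ding, J. Lee and Y. Peres. Cover times, blanket times, and
majorizing measures. \emph{Ann. of Math.} 175, 2012.

\bibitem{ER} K. Efremenko and O. Reingold. How well do random walks parallelize?
In \emph{APPROX-RANDOM}, 2009.

\bibitem{EKMRS} N. Eisenbaum, H. Kaspi, M. Marcus, J. Rosen and Z. Shi. A
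Ray-Knight theorem for symmetric Markov processes. \emph{Ann. Probab.} 28, 2000.

\bibitem{ES} R. Els\"asser and T. Sauerwald. Tight bounds for the cover time of
multiple random walks. \emph{Theoret. Comput. Sci.} 412, 2011.

\bibitem{HS} J. Hermon and P. Sousi. Covering a graph with independent walks.
arXiv preprint, 2021.

\bibitem{KKLV} J. Kahn, J. H. Kim, L. Lov\'asz and V. Vu. The cover time, the
blanket time, and the Matthews bound. In \emph{FOCS}, 2000.

\bibitem{Kigami} J. Kigami. Resistance forms, quasisymmetric maps and heat kernel
estimates. \emph{Mem. Amer. Math. Soc.} 216, 2012.

\bibitem{Lupu} T. Lupu. From loop clusters and random interlacements to the free
field. \emph{Ann. Probab.} 44, 2016.

\bibitem{Matthews} P. Matthews. Covering problems for Markov chains. \emph{Ann.
Probab.} 16, 1988.

\bibitem{Moser} J. Moser. On Harnack's theorem for elliptic differential
equations. \emph{Comm. Pure Appl. Math.} 14, 1961.

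\bibitem{RSS} N. Rivera, T. Sauerwald and J. Sylvester. Multiple random walks on
graphs: mixing few to cover many. \emph{Combin. Probab. Comput.} 32, 2023.

\bibitem{Zhai} A. Zhai. Exponential concentration of cover times. \emph{Electron.
J. Probab.} 23, 2018.

\end{thebibliography}

\end{document}
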